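# Wigner–Dyson Statistics for Two Particles with a Hubbard Interaction in a Chaotic Dot

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two particles with a non-random on-site interaction $U$ are placed in a dot of $n$ sites, whose one particle Hamiltonian belongs to the Gaussian Orthogonal Ensemble (GOE). We prove that the two-particle levels near a typical bulk energy are Poissonian for $|U|\le n^{-1/2-\tau}$ and have GOE statistics for $n^{-1/2+\tau}\le |U|\le U_0$, for any fixed $\tau,U_0>0$. At the threshold, the width $\Gamma\sim U^2/n$ of the product states meets the level spacing $\Delta_2\sim n^{-2}$. Weinmann and Pichard obtained this criterion by treating the interaction matrix elements as independent Gaussian variables. Here it is established for the interacting Hamiltonian itself, up to interactions as large as the band width. We also prove the Breit–Wigner law, with a width valid to all orders in $U$.

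---

The spectrum of one particle in a diffusive sample is governed by the ratio $g_1$ of the Thouless energy to the level spacing $\Delta_1$. When $g_1$ is large, the sample acts as a chaotic dot, and its Hamiltonian is usually represented by a GOE matrix. Two free particles do not inherit this chaos. Their levels are sums $\epsilon_a+\epsilon_b$, and neighboring sums, a distance $\Delta_2\ll\Delta_1$ apart, are built from unrelated orbitals. Any repulsion between them must come from the interaction.

Interest in this two interacting particle (TIP) problem goes back to Shepelyansky [1] and Imry [2], who argued that a local interaction enlarges the localization length. Weinmann and Pichard [3] replaced the TIP Hamiltonian of one localization volume by a Gaussian matrix with independent entries and a strong diagonal. They found that GOE rigidity extends over many levels once the golden rule width exceeds $\Delta_2$, and they tested the replacement numerically. Their matrix model, that of Rosenzweig and Porter, is now well understood through exact correlation functions [4] and through theorems on both sides of the threshold [5].

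The replacement itself has remained an assumption. It has been criticized [6], and in a chain with $g_1\approx1$ the numerical TIP statistics never reach the GOE [7]. On $n$ sites, the Gaussian model has of order $n^4$ independent entries. The true interaction has rank $n$, acts in dimension about $n^2/2$, and has no randomness of its own. Universality theorems for Gaussian perturbations [5] or randomly rotated sums [8] therefore do not apply. We know of no earlier proof of Wigner–Dyson statistics for such a Hamiltonian.

We remove the assumption for a chaotic dot. Let $h$ be an $n\times n$ GOE matrix with $\mathbb Eh_{pq}^2=(1+\delta_{pq})/n$ and levels $\epsilon_a$. On the $N=n(n+1)/2$ symmetric states, consider
$$H=h\otimes1+1\otimes h+U\sum_{p=1}^n|pp\rangle\langle pp| , \tag{1}$$
with levels $\lambda_j$ and real orthonormal eigenvectors $\psi_j$. Let $\rho_{\rm sc}$ be the semicircle density on $[-2,2]$, and put $\varrho=\rho_{\rm sc}*\rho_{\rm sc}$, $\Delta_2=1/(N\varrho(E))$ and $\Gamma=U^2/n$.

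**Theorem.** *Fix $\tau,U_0>0$ and a compact interval $\mathcal I\subset(-4,4)$ of positive length. Let $E$ be uniform on $\mathcal I$ and independent of $h$. As $n\to\infty$, the point process $\{(\lambda_j-E)/\Delta_2\}$ converges in distribution*

*(i) to the Poisson process of unit intensity, if $|U|\le n^{-1/2-\tau}$;*

*(ii) to the bulk GOE process $\mathrm{Sine}_1$ of unit intensity, if $n^{-1/2+\tau}\le|U|\le U_0$.*

We study the eigenvectors first and then the levels. The last step uses the loop equation criterion of Bourgade and Huang [9]. Reaching these equations from a mesoscopic law and an averaged ergodicity estimate follows the plan of Guionnet, Huang and Wang [10]. What is new here is the control of the correlated interaction, in particular of the four-eigenvector sums in Lemma 6.

We condition on the $\epsilon_a$ and work in the eigenbasis of $h$. The sites then become the rows $r_p$ of a Haar matrix $R\in SO(n)$. A state is a symmetric matrix $\psi$, with the Hilbert–Schmidt product $\langle\cdot,\cdot\rangle$ extended bilinearly to complex matrices. The free Hamiltonian $H_0$ is diagonal in the orthonormal product states $e_{ab}$, $a\le b$. Define
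$$v_{pq}=\tfrac12(r_pr_q^T+r_qr_p^T),\qquad x_p=v_{pp},\qquad \Omega=\sum_px_p,\qquad \psi(p,q)=\langle v_{pq},\psi\rangle .$$
We call the $v_{pq}$ site vectors. They satisfy $\sum_{p,q}v_{pq}v_{pq}^T=1$, and $\Omega$ is the identity matrix. Let $W^T\psi=(\psi(p,p))_p$, $P=WW^T$ and $K_p\psi=\psi r_p$, so that $\|K_p\psi\|^2=\sum_q\psi(p,q)^2$. With $U'=U/(n+2)$,
$$H=H_0+UP=\tilde H+U'V,\qquad \tilde H=H_0+U'(2+\Omega\Omega^T),\qquad V=(n+2)P-2-\Omega\Omega^T. \tag{2}$$
Equivalently, $H+2U'=\tilde H+UW\Lambda W^T$ with $\Lambda=1-\mathbf 1\mathbf 1^T/(n+2)$. We write $G=(H-z)^{-1}$, $\tilde G=(\tilde H-z)^{-1}$, $X_{xy}=\langle x,Xy\rangle$ and $X_{jj}=\langle\psi_j,X\psi_j\rangle$. Further,
$$m=\frac{{\rm tr}\,G}N,\qquad \tilde m=\frac{{\rm tr}\,\tilde G}N,\qquad g=\frac{{\rm tr}\,PG}n=\frac1N\sum_j\frac{\kappa_j}{\lambda_j-z},\qquad \kappa_j=\frac Nn\|P\psi_j\|^2 .$$

Let $\mathcal L=\mathcal L_{pq}$ generate the rotation $\mathcal Lr_p=r_q$, $\mathcal Lr_q=-r_p$. In sums over $p\ne q$ we abbreviate $v=v_{pq}$ and $u=x_p-x_q$. Then $\mathcal Lx_p=2v$ and $\mathcal Lv=-u$, which gives
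$$\mathcal LP=2(uv^T+vu^T),\qquad \sum_{p\ne q}\mathcal L(vx_p^T)=-V .$$
Hence $\mathbb EV=0$, and integration by parts yields, for any smooth operator $B(R)$,
$$\mathbb E\,{\rm tr}\,VB=\sum_{p\ne q}\mathbb E\langle x_p,(\mathcal LB)v\rangle . \tag{3}$$
A term $X(uv^T+vu^T)Y$ in $\mathcal LB$ contributes
$$\mathcal C(X,Y)=\sum_{p\ne q}\big(X_{x_pu}Y_{vv}+X_{x_pv}Y_{uv}\big).$$

The notation $X\prec Y$, or $X=O_\prec(Y)$, means that $|X|\le n^\nu Y$ with probability at least $1-n^{-D}$, for all fixed $\nu,D>0$ and large $n$. Our variables are bounded by powers of $n$. Such bounds therefore pass to expectations, and fine grids make them uniform in spectral parameters. We use two concentration inequalities on $SO(n)$.

(A) For a smooth symmetric-matrix-valued $F$ and an integer $t\ge2$, one has $\mathbb E\,{\rm tr}(F-\mathbb EF)^{2t}\le (Ct)^{2t}\,\mathbb E\,{\rm tr}\,Q_F^t$, where $Q_F=n^{-1}\sum_{p\neq q}(\mathcal LF)^2$ [11]. Thus $\|Q_F\|\prec\sigma^2$ implies $\|F-\mathbb EF\|\prec\sigma$.

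(B) A real $F$ that is $L$-Lipschitz for the Hilbert–Schmidt distance obeys $\mathbb P(|F-\mathbb EF|>t)\le2e^{-cnt^2/L^2}$ [12].

We also use classical consequences of the Hermite function formulas for the GOE [13]. The mean density $\rho_n$ is uniformly bounded, and $\|\rho_n-\rho_{\rm sc}\|_1\le n^{-c_0}$ for some $c_0>0$. The $k$-level correlation function, divided by $n^k$, tends to $\prod\rho_{\rm sc}$ locally uniformly at distinct points of $(-2,2)$. We may assume $\tau\le\min(c_0,1/2)$.

For bounded $f\ge0$, the GOE levels satisfy
$$\mathbb E\prod_af(\epsilon_a)\le\Big(\int f\rho_n\Big)^n . \tag{4}$$
Indeed, the left side is proportional to the volume of the convex body $\int f(y)e^{-ny^2/4}\,[0,(1,y,\dots,y^{n-1})]\,dy$. By the Brunn–Minkowski inequality its $n$-th root is concave in $f$, and so lies below its tangent at $f=1$. (Related log-concavity results appear in Ref. [14].) By (4) and a union bound, with probability tending to one,

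(R1) all $|\epsilon_a|\le3$, and no interval of length $1/n$ contains more than $\log^2n$ levels.

We assume (R1) from now on. Our first estimate compares the interaction with the distance to the energy shell.

**Lemma 1.** *Let $w=|\tilde H-\lambda|+\delta$ with $n^{-2}\le\delta\le C/n$. Suppose that ${\rm tr}\,w^{-1}\prec N$ and $(w^{-1})_{\Omega\Omega}\prec1/\delta$. Then*
$$\|w^{-1/2}v_{pq}\|\prec1,\qquad \|K_pw^{-1/2}\|+\|W^Tw^{-1/2}\|\prec(n\delta)^{-1/2},\qquad \|w^{-1/2}Vw^{-1/2}\|\prec(n/\delta)^{1/2}.$$

*Proof.* For a fixed unit state $\phi$, concentration of quadratic forms on the sphere gives $\phi(p,q)\prec(1+|\langle\Omega,\phi\rangle|)/n$. Summing over an eigenbasis of $w$ proves the first bound.

The operator $w$ preserves the diagonal matrices, and each $e_{ab}$ with $a\ne b$ is an eigenvector, with eigenvalue $w_{ab}$. We have $r_p(a)^2\prec1/n$, which gives the bound on $K_p$ for diagonal $\psi$. For off-diagonal $\psi$, use
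$$|(\psi r_p)_b|^2\le\sum_{a\neq b}\frac{r_p(a)^2}{w_{ab}}\sum_{a\neq b}w_{ab}|\psi_{ab}|^2,$$
together with $\sum_{a}w_{ab}^{-1}\prec1/\delta$, which follows from (R1).

Now let $F=w^{-1/2}Pw^{-1/2}$, so that $\|\mathbb EF\|\prec1/(n\delta)$. The first bound and the inequalities $\sum uu^T\le2nP$ and $\sum vv^T\le1$ give $\|Q_F\|\prec\|F\|+1/(n\delta)$. Taking high moments in (A), we get $\|F-\mathbb EF\|\prec(n\delta)^{-1/2}$. This proves the remaining bounds. ∎

Until we turn to the levels, $U$ is in the range (ii). Set
$$\ell=n^{\tau/100},\qquad \eta_0=\Gamma/\ell,\qquad w_\delta=|\tilde H-E_0|+\delta,\qquad w=w_\Gamma ,$$
$$m_*=\int\frac{\varrho(y)\,dy}{y-E_0-i0},\qquad g_*=\frac{m_*}{1+Um_*},\qquad \kappa=|1+Um_*|^{-2}.$$
For $E_0\in\mathcal I$, both ${\rm Im}\,m_*=\pi\varrho(E_0)$ and $|1+Um_*|$ are bounded above and below. We call $E_0\in\mathcal I$ *regular* if

(R2) ${\rm tr}\,w^{-1}\le N\log^2n$ and $(w^{-1})_{\Omega\Omega}\le n\log^2n$;

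(R3) $|\tilde m(\zeta)-m_*|\le\ell^{-20}$ whenever $|\zeta-E_0|\le\ell^2\Gamma$ and ${\rm Im}\,\zeta\ge\Gamma/\ell^2$.

**Lemma 2.** *The measure of the non-regular energies tends to zero in probability.*

*Proof.* Integration over $E_0$ and Markov's inequality give (R2) outside a set of measure $O(1/\log n)$.

Let $\mu$ be the empirical measure of the $\epsilon_a$, and let $d(\zeta)$ be the difference of the Stieltjes transforms of $\mu*\mu$ and $\varrho$. By (4) and Hoeffding's lemma, $\mathbb E|\hat\mu(t)-\hat\rho_n(t)|^4\le C/n^2$ for every $t$. With $\eta=\Gamma/(2\ell^2)$, Plancherel's formula gives
$$\mathbb E\int|d(y+i\eta)|^2dy=2\pi\int_0^\infty\mathbb E|\hat\mu^2-\hat\rho_{\rm sc}^2|^2e^{-2\eta t}dt\le C\Big(\frac1{n^2\eta}+\frac1n+n^{-2c_0}\Big)\le C\ell^{-198}.$$
By Poisson's formula, the supremum of $|d(\zeta-2U')|$ over the region in (R3) is at most $C\ell^4$ times a Poisson average of $|d(\cdot+i\eta)|$ centered at $E_0-2U'$. It is thus below $\ell^{-21}$ outside a set of expected measure $o(1)$.

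The transform of $\varrho$ is Lipschitz, since $\hat\varrho(t)=O(t^{-3})$. Finally, the pairs $a=b$ and the rank one term of $\tilde H$ change $\tilde m$ by $O_\prec(1/n+1/(N\eta))$. ∎

Fix a regular $E_0$ and let $I=[E_0-\Gamma,E_0+\Gamma]$. We write $j\in I$ for $\lambda_j\in I$. Lemma 1 applies to $w_\delta$ for $\Gamma\le\delta\le\delta_1:=(1+U_0^2)/n$. The next lemma transfers it to the interacting resolvent.

**Lemma 3.** *For $\Gamma\le\delta\le\delta_1$ and $|z-E_0|\le C\delta$,*
$$\|w_\delta^{1/2}G(z)w_\delta^{1/2}\|\prec1+\delta/|{\rm Im}\,z| . \tag{5}$$
*For $j\in I$,*
$$\|w^{1/2}\psi_j\|^2\prec\Gamma,\qquad\|K_p\psi_j\|^2\prec1/n,\qquad V_{jj}\prec|U|,\qquad\kappa_j+\kappa_j^{-1}\prec1 . \tag{6}$$

*Proof.* Fix a small $\nu>0$. It suffices to find $\delta'\in[\delta,n^{3\nu}\delta]$ such that $\|w_{\delta'}^{1/2}G(z')w_{\delta'}^{1/2}\|\prec1$ at $z'=E_0+i\delta'$. Then (5) follows from
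$$G(z)=G(z')+(z-z')G(z')^2+(z-z')^2G(z')G(z)G(z').$$

If $|U|\le n^{-\nu}$, take $\delta'=\min(n^\nu\delta,\delta_1)$. Lemma 1 gives $\|w_{\delta'}^{-1/2}U'Vw_{\delta'}^{-1/2}\|\prec n^{-\nu/2}$, so a Neumann series applies.

Otherwise take $\delta'=n^{\nu-1}$, $\tilde G=\tilde G(z'+2U')$ and $T=W^T\tilde GW$. Then
$$G(z')=\tilde G-U\tilde GW\Lambda(1+UT\Lambda)^{-1}W^T\tilde G ,$$
and by Lemma 1 we need only bound the inverse. Let $f$ be ${\rm Re}\,\tilde G$ or ${\rm Im}\,\tilde G$, and let $F=W^TfW$. Since $\mathcal LW=2v(e_p-e_q)^T$,
$$n\|Q_F\|\le C\max_p\sum_s\|K_pfx_s\|^2+C\|fW\|^2 .$$
Here $\|fW\|^2$ and $\|fx_s\|^2$ are $O_\prec(1/\delta')$. For $s\ne p$, conditioning on $r_s$ gives $\|K_pfx_s\|^2\prec\|fx_s\|^2/n$. So (A) yields $\|T-\mathbb ET\|\prec n^{-\nu/2}$.

The matrix $\mathbb ET$ is permutation invariant. By (2), (R2) and (R3), its eigenvalue is $m_*+o(1)$ on $\mathbf 1^\perp$ and $O_\prec(1)$ on $\mathbf 1$. On $\mathbf 1$ we have $\Lambda=2/(n+2)$. Hence the inverse is bounded, which proves (5).

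Applying (5) to $\psi_j=(\lambda_j-z)G(z)\psi_j$, with $z=E_0+i\Gamma$, gives the first bound in (6). Lemma 1 then gives the others, except for that on $\kappa_j^{-1}$.

For this last bound we use $(n+2)\|P\psi_j\|^2\ge2+V_{jj}$, which settles the case $|U|\le n^{-\nu}$. Otherwise put $\lambda=\lambda_j+2U'$, $\delta=n^{-1-3\nu}$ and $w'=|\tilde H-\lambda|+\delta$. Lemma 1 applies to $w'$, uniformly in $\lambda$: use (R3) on the dyadic scales between $\delta$ and $C/n$, and (R2) for the rest and for $\Omega$. Pairing the equation $(\tilde H-\lambda)\psi_j=-UW\Lambda W^T\psi_j$ with ${\rm sgn}(\tilde H-\lambda)\psi_j$ gives
$$\|w'^{1/2}\psi_j\|^2\prec\delta+\|P\psi_j\|^2/(n\delta).$$
If $\|P\psi_j\|^2\le n^{-1-6\nu}$, it follows that $V_{jj}\prec(n\delta)^{1/2}=n^{-3\nu/2}$. This contradicts $V_{jj}\le-2+o(1)$. ∎

We can now resolve the product states on scales below their width.

**Lemma 4.** *Let $|{\rm Re}\,z-E_0|\le2\Gamma$ and $\eta_0/2\le{\rm Im}\,z\le\Gamma$. For $p\ne q$, each of*
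$$G_{x_px_p}-g_*,\qquad G_{vv}-\frac{m_*}2,\qquad G_{x_px_q},\qquad G_{x_pv},\qquad \frac{{\rm tr}\,VG}{2UN}+g_*m_* \tag{7}$$
*is $O_\prec(\ell^{-20})$. For deterministic states $x,y$,*
$$G_{xy}(z)-\tilde G_{xy}(z+2U'Ug_*)\prec\ell^{-20}\,\|w^{-1/2}x\|\,\|w^{-1/2}y\| . \tag{8}$$

*Proof.* Let $y$ be a site vector, or deterministic with $\|w^{-1/2}y\|\le1$. Lemmas 1 and 3 give
$$\|w^{1/2}Gy\|\prec\ell,\qquad \|W^TGy\|+\max_p\|K_pGy\|\prec\ell/|U| .$$
Take two such vectors $x,y$. The derivative $\mathcal LG=-2UG(uv^T+vu^T)G$ contributes $O_\prec(\ell^4/(nU^2))$ to $Q_F$ for $F=G_{xy}$. Rotating a site vector $x=v_{st}$ adds at most $Cn^{-1}(\|K_sGy\|^2+\|K_tGy\|^2)$, and similarly for $y$. By (A),
$$G_{xy}-\mathbb EG_{xy}\prec\theta:=\frac{\ell^2}{|U|\sqrt n}\le\ell^{-98}.$$

The quantities $g$, $m$ and $G_{\Omega\Omega}/n$ are $O_\prec(\ell)$. Permutation and sign symmetry give
$$\mathbb EG_{x_px_p}=\mathbb Eg,\qquad \mathbb EG_{vv}=\tfrac12\mathbb Em+O_\prec(\ell/n),\qquad \mathbb EG_{x_px_q}\prec\ell/n,\qquad \mathbb EG_{x_pv}=0 .$$
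For deterministic $x,y$ with $\|w^{-1/2}y\|\le1$, identity (3) and Cauchy–Schwarz now yield
$$\mathbb E\langle x,VGy\rangle=-2U\sum_{p\ne q}\mathbb E\,x(p,q)\big(G_{x_pu}G_{vy}+G_{x_pv}G_{uy}\big)=-2U\,\mathbb Eg\;\mathbb EG_{xy}+O_\prec\big(|U|\theta\ell\,\Gamma^{-1/2}\|x\|\big).$$
We used that $\|Gy\|$ and $\sqrt n\|W^TGy\|$ are $O_\prec(\ell\,\Gamma^{-1/2})$. The omitted term $\mathbb Eg\,\langle x,PGy\rangle$ is within the error.

Put $\zeta=z+2U'U\,\mathbb Eg$. We have shown that $(\tilde H-\zeta)\mathbb EG=1+Z$ with $\|Zw^{1/2}\|\prec\theta\ell\,\Gamma^{1/2}$. Since ${\rm Im}\,\zeta\ge{\rm Im}\,z$ and $|\zeta-E_0|\prec\ell\Gamma$, it follows that
$$\|w^{1/2}(\mathbb EG-\tilde G(\zeta))w^{1/2}\|\prec\theta\ell^3 .$$
Conditions (R2) and (R3) then give $\mathbb Em=m_*+O_\prec(\ell^{-20})$.

Next, (3) with $B=G$ gives
$$\mathbb E\,{\rm tr}\,VG=-2U\,\mathbb E\,\mathcal C(G,G)=-2UN\big(\mathbb Eg\,\mathbb Em+O_\prec(\theta\ell)\big).$$
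By (2), the left side also equals $2N(\mathbb Eg-\mathbb Em+O_\prec(\ell/n))$. Hence $\mathbb Eg=g_*+O_\prec(\ell^{-20})$. In particular ${\rm Im}\,\zeta\ge c\Gamma$ and $|\zeta-E_0|\le C\Gamma$, so $\|w^{1/2}\tilde G(\zeta)w^{1/2}\|\le C$, and (8) follows.

Finally,
$$\mathcal L\,{\rm tr}\,VG=4(n+2)G_{uv}-4U(GVG)_{uv}\prec n\ell^2 .$$
By (A), ${\rm tr}\,VG$ fluctuates by $O_\prec(N|U|\theta)$. ∎

For $a\ne b$, Eq. (8) is the Breit–Wigner law for a single product state:
$$G_{e_{ab}e_{ab}}(z)=\frac{1+O_\prec(\ell^{-20})}{\epsilon_a+\epsilon_b+\Sigma-z},\qquad \Sigma=\frac{2U'}{1+Um_*},\qquad \Gamma_{\rm BW}=-2\,{\rm Im}\,\Sigma=\frac{4\pi\varrho(E_0)\,U^2}{(n+2)\,|1+Um_*|^2}. \tag{9}$$
A width of this ladder form was derived diagrammatically for a chain in Ref. [15]. Since $\langle x,\psi_j\rangle^2\le\eta_0\,{\rm Im}\,G_{xx}(\lambda_j+i\eta_0)$, Eq. (8) also gives, for $j\in I$ and all $a\le b$,
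$$\langle e_{ab},\psi_j\rangle^2\prec1/\ell,\qquad\langle\Omega,\psi_j\rangle^2\prec1/\ell,\qquad V_{jj}+2=2\kappa_j+O_\prec(1/\ell). \tag{10}$$

For any operator $Y$, let $|Y|_s$ be the sum over $p\ne q$ of the moduli of its entries between $x_p$, $x_q$ and $v_{pq}$. Then (7) implies
$$\mathcal C(G,Y)=g_*\,{\rm tr}\,Y+O_\prec(\ell^{-20}|Y|_s),\qquad \mathcal C(Y,G)=\frac{m_*}2\,{\rm tr}\,(V+2)Y+O_\prec(\ell^{-20}|Y|_s). \tag{11}$$
In the lower half-plane, $m_*$ and $g_*$ are replaced by their conjugates. We now show that most eigenvectors have nearly the same double occupancy.

**Lemma 5.** *Let $A=V-2(\kappa-1)$. Then $\mathbb E\sum_{j\in I}A_{jj}^2\prec N\Gamma U^2/\ell$.*

*Proof.* Let ${\rm Re}\,z\in I$ and ${\rm Im}\,z=\eta_0$. Take $G_1,G_2\in\{G(z),G(\bar z)\}$ and $B=G_1AG_2$. As $\kappa-1=O(U)$, Lemmas 1 and 3 give $|B|_s\prec Nn\ell^2/|U|$.

By (7), ${\rm tr}\,AG/N$ equals $2(g_*-\kappa m_*)+O_\prec(|U|\ell^{-20})$, and this constant is real. Taking the imaginary part if $G_1\ne G_2$, and using Cauchy's estimate if $G_1=G_2$, we get
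$${\rm tr}\,B\prec N|U|\ell^{-20}/\eta_0\le Nn/|U| .$$
Identity (3) reads
$$\mathbb E\,{\rm tr}\,VB=\mathbb E\big[-2U\mathcal C(G_1,B)-2U\mathcal C(B,G_2)+2(n+2)\mathcal C(G_1,G_2)\big].$$
The last term is $O_\prec(nN)$. By (11), $(1+Um_*)\,\mathbb E\,{\rm tr}\,VB\prec nN$, with $m_*$ conjugated when $G_2=G(\bar z)$. Hence $\mathbb E\,{\rm tr}\,AB\prec nN$.

Combining the four choices gives $\mathbb E\,{\rm tr}(A\,{\rm Im}\,G\,A\,{\rm Im}\,G)\prec nN$. In the eigenbasis of $H$ this trace has nonnegative terms. The levels within $\eta_0$ of ${\rm Re}\,z$ therefore contribute $O_\prec(\eta_0^2nN)$ to $\mathbb E\sum A_{jj}^2$. Now cover $I$ by $O(\ell)$ such windows. ∎

The next lemma takes the place of the assumed independence of the matrix elements. It rests on a counting argument: the eigenvectors lie close to a space of dimension about $n$, which is small enough for a union bound. Put $\gamma=\ell^{-1/80}$.

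**Lemma 6.** *For $i,j,k,l\in I$,*
$$\sum_{p\ne q}\psi_i(p,p)\big[\psi_j(p,p)-\psi_j(q,q)\big]\psi_k(p,q)\psi_l(p,q)=\frac{\langle\psi_i,P\psi_j\rangle}n\,\delta_{kl}+O_\prec(\gamma/N). \tag{12}$$

*Proof.* Write $[\alpha]=n^{-1}\sum_p\alpha_p$. We first show that, simultaneously for all $\alpha,\beta\in[-1,1]^n$,
$$\sum_{p,q}\alpha_p\beta_q\psi_k(p,q)\psi_l(p,q)=[\alpha][\beta]\,\delta_{kl}+O_\prec(\ell^{-1/8}). \tag{13}$$

Let $D=\ell^{1/4}$. Let $\mathcal S$ be spanned by all the $e_{aa}$ and by the $e_{ab}$ with $w_{ab}\le D/n$. By (R1), matrices in $\mathcal S$ have $O_\prec(D)$ nonzero entries per row, so $\dim\mathcal S\prec nD$. By (6), projecting $\psi_k$ and $\psi_l$ on $\mathcal S$ changes them by $O_\prec(D^{-1/2})$ in norm. By (10), the projected matrices have trace at most $1$ in modulus and operator norm at most $L=n^\nu D\ell^{-1/2}$.

Fix $\psi,\phi$ in the unit ball of $\mathcal S$ obeying these two bounds. The corresponding sum is
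$${\rm tr}\big({\rm diag}(\alpha)\,R\psi R^T\,{\rm diag}(\beta)\,R\phi R^T\big),$$
which is $4L$-Lipschitz in $R$. Its mean is $[\alpha][\beta]\langle\psi,\phi\rangle+O(1/n)$, by exchangeability of the sites and $\mathbb E\,\psi(p,p)\phi(p,p)=O(n^{-2})$. A net of mesh $1/n$ for $(\psi,\phi,\alpha,\beta)$ has logarithmic size $O_\prec(nD)$. So (B) bounds all the deviations at once by $O_\prec(LD^{1/2})$. This proves (13).

We wish to use the weights $\alpha^j_p=n\psi_j(p,p)$, for which $[(\alpha^j)^2]\prec1$. They need not be bounded, so let $J=\{p:|\alpha^j_p|>\gamma^{-4}\}$. Then $|J|\prec n\gamma^8$, and we claim that
$$n^{-1}\sum_{p\in J}(\alpha_p^j)^2\prec\gamma^2 . \tag{14}$$

Take ${\rm Re}\,z\in I$, ${\rm Im}\,z=\eta=\gamma^2/n$, and $F=W^T\,{\rm Im}\,G(z)\,W$. Permutation invariance gives $\|\mathbb EF\|\le2\,\mathbb E\,{\rm Im}\,g+\mathbb E\,{\rm Im}\,G_{\Omega\Omega}/n$. This is $O_\prec(1)$, by Lemma 4 if $\eta\le\Gamma$ and by (5) otherwise.

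Let $\mathcal G$ be the set of $R$ on which Lemma 1 and (5) hold for $\delta=\delta_1$, with factors $n^\nu$. For $R,R'\in\mathcal G$, the vector $(W-W')^T\psi$ has entries $(r_p-r_p')^T\psi(r_p+r_p')$. The bound on $K_p$ thus gives
$$\|(W-W')^Tw_{\delta_1}^{-1/2}\|\le Cn^\nu\|R-R'\|_{\rm HS}.$$
By the resolvent identity, $F$ is $n^{C\nu}\gamma^{-4}$-Lipschitz on $\mathcal G$, in operator norm.

For a unit vector $y$, extend $y^TFy$ from $\mathcal G$ to $SO(n)$ with the same Lipschitz constant. This changes its mean by $o(1)$. The unit vectors supported on at most $n^{1+\nu}\gamma^8$ sites have a $1/4$-net, on each support, of total logarithmic size $O(n^{1+\nu}\gamma^8\log n)$. So (B) gives $y^TFy\le n^{C\nu}$ for all of them at once. Choosing ${\rm Re}\,z$ within $\eta$ of $\lambda_j$, we get $\sum_{p\in J}\psi_j(p,p)^2\prec\eta$. This is (14).

Now $n^2$ times the left side of (12) is
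$$\sum_{p,q}(\alpha^i_p\alpha^j_p-\alpha_p^i\alpha_q^j)\,\psi_k(p,q)\psi_l(p,q).$$
Set to zero the weights exceeding $\gamma^{-4}$ in modulus. By Cauchy–Schwarz, (14) and the bound on $K_p$ in (6), this costs $O_\prec(\gamma)$, both in the sum and in the averages $[\cdot]$. Then (13) applies, with error $\gamma^{-8}\ell^{-1/8}=\gamma^2$. Finally $[\alpha^i\alpha^j]=n\langle\psi_i,P\psi_j\rangle$, while $[\alpha^j]=\langle\Omega,\psi_j\rangle\prec\ell^{-1/2}$. ∎

We now turn to the levels and prove the Theorem, treating the two sides of the threshold in turn.

**(i) $\Gamma\ll\Delta_2$.** By Markov's inequality, Lemma 1 applies to $w=|\tilde H-E|+n^{-2}$ for all $E$ outside a set of measure $o(1)$. It gives $\pm U'V\le n^{-\tau/2}w$ with overwhelming probability. By the min-max principle, the ordered levels of $H$ and $\tilde H$ satisfy
$$|\lambda_j-\tilde\lambda_j|\le n^{-\tau/2}\big(|\tilde\lambda_j-E|+n^{-2}\big).$$
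They therefore have the same local limit. The $\tilde\lambda_j$ are the sums $\epsilon_a+\epsilon_b+2U'$ with $a<b$, together with $n$ further levels. For most $E$, these further levels are at least $n^{-3/2}$ away.

It remains to compute the factorial moments of the number of sums in $E+\Delta_2J$, for a bounded Borel set $J$. Apply (4) to $f=1+\sum_{i\le k}1_{I_i}/(n\int_{I_i}\rho_n)$ with small disjoint intervals $I_i$. This bounds the $k$-level correlation function by $(en)^k\prod\rho_n$.

A connected cluster of pairs involving $t$ orbitals then contributes $O(n^tN^{1-t})$, which vanishes for $t\ge3$. For $k$ disjoint pairs, factorization of the correlation functions and dominated convergence give $|J|^k$. These are the Poisson moments.

**(ii) $\Gamma\gg\Delta_2$.** We prove a stronger statement. Keep the $\epsilon_a$ and a regular $E_0$ fixed, and take $E$ uniform on $[E_0-\Gamma/2,E_0+\Gamma/2]$, independent of $R$. Averaging over $E_0$ with Lemma 2 then gives the Theorem. Define
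$$\mathcal M=1+\frac1N\sum_{j\in I}\frac1{|\lambda_j-E|+1/N},\qquad \mathcal E=\frac1{N|U|}\sum_{j\in I}\frac{|A_{jj}|}{|\lambda_j-E|+1/N}.$$
By Lemma 4, $I$ contains $O_\prec(N\Gamma)$ levels. Integrating over $E$ and using Lemma 5, we get $\mathbb E\mathcal E\prec\ell^{-1/2}$.

Consider points $z$ with $|{\rm Re}\,z-E|\le C/N$ and $c/N\le|{\rm Im}\,z|\le\eta_0$. Let $z_0=E\pm i\eta_0$ lie in the same half-plane as $z$, and write
$$G(z)=G^\circ+X,\qquad X=\sum_{j\in I}c_j\psi_j\psi_j^T,\qquad c_j=\frac1{\lambda_j-z}-\frac1{\lambda_j-z_0}.$$
We have $\sum_{j\in I}|c_j|\le CN\mathcal M$, so $|X|_s\prec N\mathcal M$ by (6).

For $j\notin I$, we have $|c_j|\le C\eta_0|\lambda_j-z'|^{-2}$ with $z'=E_0+i\Gamma$. By (5), the entries of $G^\circ-G(z_0)$ between site vectors are $O_\prec(1/\ell)$. By Lemma 1 and (R2), its trace against $V$ is $O_\prec(\eta_0|U|\Gamma^{-1}\|w^{1/2}G(z')\|_{\rm HS}^2)=O_\prec(N|U|/\ell)$.

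Thus $G^\circ$ obeys (7) and (11), with $\ell^{-1}$ in place of $\ell^{-20}$. Consequently
$$m=m_*+\frac1N\sum_{j\in I}c_j,\qquad g=g_*+\frac1N\sum_{j\in I}c_j\kappa_j,\qquad \frac{{\rm tr}\,VG}{2UN}=-g_*m_*+\sum_{j\in I}\frac{c_jV_{jj}}{2UN}, \tag{15}$$
each up to $O_\prec(1/\ell)$. All three quantities are $O_\prec(\mathcal M)$.

Expand $\mathcal C(G,G)$ bilinearly. Use (10) and (11) for the terms containing $G^\circ$, and Lemma 6 for $\mathcal C(X,X)$. This gives
$$\frac{\mathcal C(G,G)}N=gm+\frac1{N^2}\sum_{j\in I}\kappa_jc_j^2+O_\prec(\gamma\mathcal M^2)=gm+\frac{g'}N+O_\prec(\gamma\mathcal M^2).$$
In the last step, replacing $c_j$ by $(\lambda_j-z)^{-1}$ and restoring the levels outside $I$ costs $O_\prec(\mathcal M/(N\eta_0))$.

For another such point $z_k$, we have $\mathcal Lm(z_k)=-4U(G(z_k)^2)_{uv}/N$. The levels outside $I$ contribute $O_\prec(1/(N\Gamma))$ to the site entries of $G(z_k)^2/N$. Lemma 6 therefore gives, in the same way,
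$$\frac1{2UN}\sum_{p\ne q}G_{x_pv}(z)\,\mathcal Lm(z_k)=-\frac2{N^2}\,\partial_{z_k}\frac{g(z)-g(z_k)}{z-z_k}+O_\prec(\gamma\mathcal M^2).$$
Now apply (3) to $B=G(z)\Phi$, with $\Phi=\prod_{k=1}^dm(z_k)$. We obtain
$$\mathbb E\Big[\Big(\frac{{\rm tr}\,VG}{2UN}+gm+\frac{g'}N\Big)\Phi\Big]+\frac2{N^2}\sum_{k=1}^d\mathbb E\Big[\partial_{z_k}\frac{g(z)-g(z_k)}{z-z_k}\prod_{l\ne k}m(z_l)\Big]\prec\gamma\,\mathbb E\mathcal M^{d+2}. \tag{16}$$

We first use (16) to bound $\mathcal M$, in the spirit of Ref. [16]. Take $z=E+i\eta$ with $1/N\le\eta\le\eta_0$, and $\Phi=m(z)^{t-1}m(\bar z)^t$. Apart from $gm\Phi=g|m|^{2t}$, every term on the left is $O_\prec(\mathcal M^{2t})$.

Let $y(\eta)=N^{-1}\sum_{j\in I}{\rm Im}\,(\lambda_j-z)^{-1}$. Then $y\le|m|$, and $y\prec{\rm Im}\,g$ by the lower bound on $\kappa_j$. The imaginary part of (16) gives
$$\mathbb E\,y(\eta)^{2t+1}\prec\mathbb E\mathcal M^{2t}+\gamma\,\mathbb E\mathcal M^{2t+1}.$$
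On the other hand, $\mathcal M\le1+C\sum y(\eta)$, summed over dyadic $\eta\in[1/N,\Gamma]$, and the terms with $\eta\ge\eta_0$ are $O_\prec(1)$ by Lemma 4. Hölder's inequality yields $\mathbb E\mathcal M^{2t+1}\prec1$ for every $t$. Hence $\mathcal M\prec1$.

We may now replace $V_{jj}$ by $2(\kappa-1)$ and $\kappa_j$ by $\kappa$ in (15) and in the derivatives of $g$. By (10), the error is $O_\prec(\mathcal E+1/\ell)$, whose expectation is $O_\prec(\ell^{-1/2})$. The first two terms in (16) then combine through the identity
$$\frac{\kappa-1}U(m-m_*)-g_*m_*+\big[g_*+\kappa(m-m_*)\big]m=\kappa\,(m-m_*)(m-\bar m_*).$$
The constant $\kappa$ is thus common to all terms and drops out. Set
$$s(\omega)=\frac1{{\rm Im}\,m_*}\Big[m\Big(E+\frac{\omega}{N\,{\rm Im}\,m_*}\Big)-{\rm Re}\,m_*\Big].$$
Up to a real constant, $s$ is the Stieltjes transform of the points $\pi N\varrho(E_0)(\lambda_j-E)$. For every $d\ge0$, uniformly for $\omega,\omega_k$ in compact subsets of $\mathbb C\setminus\mathbb R$, we have proved that
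$$\mathbb E\Big[\big(s'(\omega)+s(\omega)^2+1\big)\prod_{k=1}^ds(\omega_k)\Big]+2\sum_{k=1}^d\mathbb E\Big[\partial_{\omega_k}\frac{s(\omega)-s(\omega_k)}{\omega-\omega_k}\prod_{l\ne k}s(\omega_l)\Big]\longrightarrow0 . \tag{17}$$

Theorem 1.9 of Ref. [9], for $\beta=1$, applies to random Nevanlinna functions generated by point configurations and having all moments. It states that (17) forces the configurations to converge in distribution, for the vague topology, to $\mathrm{Sine}_1$ with intensity $1/\pi$. Since $\varrho(E)/\varrho(E_0)\to1$, this completes the proof. ∎

We close with the meaning of these results for the TIP problem. By (9), the ratio that serves as a two-particle conductance in Refs. [2,3] is, to leading order,
$$\frac{\Gamma_{\rm BW}}{\Delta_2}=\frac{2\pi\varrho^2\,nU^2}{|1+Um_*|^2}.$$
The golden rule gives the numerator. The denominator corrects it when $U$ is comparable with the band width, and there the sign of $U$ matters away from the band center. The local statistics depend on neither: they are those of the GOE whenever this ratio grows like a power of $n$.

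The Theorem concerns a dot described by the GOE, which models the limit $g_1\to\infty$. It is therefore consistent with the intermediate statistics seen for $g_1\approx1$ [7]. It involves an average over energy, although a window of width $\Gamma$ suffices in case (ii). We have not treated the critical window $|U|=n^{-1/2+o(1)}$, the rigidity over a growing number of levels, or the pair localization length of a chain.

To summarize, the randomness of the one particle orbitals and a fixed contact interaction are enough to produce Wigner–Dyson statistics for two particles in a chaotic dot. The transition from Poisson statistics takes place at $|U|=n^{-1/2+o(1)}$, where $\Gamma$ crosses $\Delta_2$.

---

[1] D. L. Shepelyansky, Phys. Rev. Lett. **73**, 2607 (1994).

[2] Y. Imry, Europhys. Lett. **30**, 405 (1995).

[3] D. Weinmann and J.-L. Pichard, Phys. Rev. Lett. **77**, 1556 (1996); cond-mat/9602004.

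[4] H. Kunz and B. Shapiro, cond-mat/9802263; K. M. Frahm, T. Guhr and A. Müller-Groeling, cond-mat/9801298; N. Datta and H. Kunz, cond-mat/0006488.

[5] B. Landon, P. Sosoe and H.-T. Yau, Adv. Math. **346**, 1137 (2019); P. von Soosten and S. Warzel, Electron. J. Probab. **23**, no. 70 (2018); G. Cipolloni, L. Erdős and J. Henheik, arXiv:2607.02446.

[6] T. Vojta, R. A. Römer and M. Schreiber, cond-mat/9702241.

[7] X. Waintal, D. Weinmann and J.-L. Pichard, cond-mat/9801134.

[8] Z. Che and B. Landon, arXiv:1701.00513.

[9] P. Bourgade and J. Huang, *Loop equations characterize random matrix statistics*, arXiv:2607.07617.

[10] A. Guionnet, J. Huang and X. Wang, *Bulk universality for polynomials of Wigner matrices*, arXiv:2612.10014.

[11] D. Huang and J. A. Tropp, Bernoulli **27**, 1724 (2021); arXiv:2006.16561. We use their polynomial moment bound, with the Poincaré constant $O(1/n)$ of $SO(n)$.

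[12] M. Gromov and V. D. Milman, Amer. J. Math. **105**, 843 (1983); E. S. Meckes, *The Random Matrix Theory of the Classical Compact Groups* (Cambridge University Press, 2019), Ch. 5.

[13] M. L. Mehta, *Random Matrices*, 3rd ed. (Elsevier, 2004); P. J. Forrester, N. E. Frankel and T. M. Garoni, math-ph/0508031.

[14] N. Anari, K. Liu, S. Oveis Gharan and C. Vinzant, *Log-concave polynomials II*, Proc. 51st ACM STOC (2019).

[15] Ph. Jacquod, D. L. Shepelyansky and O. P. Sushkov, cond-mat/9605141.

[16] P. Bourgade, K. Mody and M. Pain, Commun. Math. Phys. **390**, 1017 (2022).
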